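\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eproof}{\hfill$\Box$\par\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\dv}{\operatorname{div}}

\title{Quantitative uniqueness for the Anderson Hamiltonian with white noise potential in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, almost surely, the renormalized Schr\"odinger operator with
white noise potential on the three-dimensional torus has the strong unique
continuation property at every point. Eigenfunctions of energy at most
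$\lambda$ vanish to order at most $C\lambda^{1/2+\epsilon}$, and their linear
combinations obey the Lebeau--Robbiano spectral inequality. A random matrix
bound gives a Carleman estimate and three-sphere inequalities for rough
log-normal conductivities. A second Carleman estimate turns these into
doubling inequalities.
\end{abstract}

\section{Introduction}\label{sec1}

Let $\xi$ be Gaussian white noise on $\T^3=(\R/2\pi\Z)^3$, and let
$\Omega\subset\T^3$ be open and connected. We ask how fast a nonzero solution of
\begin{equation}\label{and}
|\cH u|\le K|u|\quad\text{in }\Omega,\qquad
\cH=\lim_{\kappa\to0}(-\Delta+\xi_\kappa+c_\kappa),
\end{equation}
can vanish at a point. Here $\xi_\kappa$ is a mollification of $\xi$ and the
$c_\kappa$ are divergent constants. The operator $\cH$ is the continuous
Anderson Hamiltonian, constructed in \cite{AC} in dimension two and in
\cite{Lab,GUZ} in dimension three. Its definition is recalled in
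Section~\ref{sec4}. Since $\xi$ is a distribution of regularity just below
$-3/2$, theorems for $L^p$ potentials such as \cite{JK} do not apply. In
dimensions one and two, Moench \cite{Mo} proved unique continuation for the
eigenfunctions and Courant's nodal theorem, with an application to control in
dimension one. The planar proof rests on quasiconformal maps. In dimension
three we know of no earlier result, even for solutions vanishing on an open
set. We settle this case, in quantitative form.

Division by the ground state turns \eqref{and} into a divergence form
inequality with a scalar coefficient. That coefficient is H\"older continuous
of every exponent below $1/2$, but not of exponent $1/2$. The frequency
function of Garofalo and Lin \cite{GL} and the Carleman estimates of Donnelly
and Fefferman \cite{DF} are designed for coefficients that are at least
Lipschitz. For H\"older continuous matrix coefficients unique continuation can
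fail \cite{Pl,KM}. For scalar coefficients the best result known to us is that
of Jeznach \cite{Jez}, which requires an exponent above $2/3$.

Our plan comes from the work of Lin, Nagayasu and Wang \cite{LNW} on powers of
the Laplacian, which builds on \cite{LNaW}; a qualitative argument with two
weights is in \cite{Ho2}. The weight $\exp(\frac\beta2(\log|x|)^2)$ gives
three-sphere inequalities so good that the growth rate of a solution at scale
$t$ is below every negative power of $t$. A Carleman estimate with weight
$|x|^{-m}$ is then needed only on a ball whose radius is a negative power of
$m$. On such a ball any H\"older coefficient is a small perturbation of a
constant, so probability enters only in the first step. There we use a
Liouville transform with a mollified coefficient, a device familiar from the
Calder\'on problem \cite{PPU}, and estimate the remaining Gaussian term as a
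random matrix. Square root cancellation of a random potential between thin
frequency shells goes back to \cite{SSW,Bo}, and matrix concentration is used
for the lattice Anderson model in \cite{BDH}. Here the shells are replaced by
the singular subspaces of the conjugated Laplacian.

To state the results, let $(e_k)_{k\in\Z^3}$ be the real trigonometric
orthonormal basis of $L^2(\T^3)$, where $e_k$ has frequencies $\pm k$. Let
$g_k$ be independent standard Gaussian variables and, with deterministic
$\sigma_k$, put
\begin{equation}\label{field}
X=\sum_k\sigma_kg_ke_k,\qquad |\sigma_k|\le C(1+|k|)^{-3/2-s},\qquad
\tfrac14<s\le\tfrac12.
\end{equation}
White noise corresponds to $s=1/2$. Fix $n\ge3$ and write
$z=(x,y)\in\R^3\times\R^{n-3}$. All solutions are real valued. We consider
\begin{equation}\label{gamma}
\gamma(z)=e^{2X(x)+2R(z)},\qquad \|R\|_{C^{1/2}(\R^n)}\le K_0,
\end{equation}
where $R$ may depend on $X$ in any way, and the inequality
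\begin{equation}\label{ineq}
|\dv(\gamma\nabla w-F)|\le K_0(|w|+|\nabla w|)\quad\text{in }B_r(z_0).
\end{equation}
Here $w\in H^1(B_r(z_0))$, $F\in L^2(B_r(z_0))$, and the divergence is assumed
to be a function. We write $M(t)=\|w\|_{L^2(B_t(z_0))}$. Constants in the
theorems may depend on the sample of $X$ or $\xi$.

\begin{theorem}\label{thm1}
There is $\rho_0\in(0,1/16)$ such that, for each $\rho\in(0,\rho_0]$, the
following holds almost surely. For every $K_0$ there are $r_0\in(0,1)$ and $C$
such that \eqref{gamma} and \eqref{ineq}, with any $z_0\in\R^n$ and
$r\le r_0$, imply
\begin{equation}\label{three}
M(\rho r)\le C\big(M(\rho^2r)+r\|F\|_{L^2}\big)^{1/5}
\big(M(r)+r\|F\|_{L^2}\big)^{4/5}.
\end{equation}
\end{theorem}

\begin{remark}
The exponent $1/5$ stays fixed as $\rho\to0$, and the proof of the next
theorem depends on this. The choice $X=0$ is allowed, so deterministic scalar
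coefficients of class $C^{1/2}$ are included.
\end{remark}

\begin{theorem}\label{thm2}
Almost surely, for all $\epsilon>0$ and $K_0$ there are $\rho,r_0\in(0,1)$ and
$C$ with the following property. If $w\not\equiv0$ satisfies \eqref{gamma} and
\eqref{ineq} with $F=0$ and $r\le r_0$, then $M>0$ on $(0,r]$ and
\begin{equation}\label{doub}
\log\frac{M(2\delta)}{M(\delta)}\le
C\Big(1+\log\frac{M(r)}{M(\rho r)}\Big)^{1+\epsilon},\qquad0<\delta\le r/2.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm3}
Almost surely, for all $\Omega$ and $K$, every nonzero solution $u$ of
\eqref{and} and every $x_0\in\Omega$, there is $C$ such that
\[
0<\|u\|_{L^2(B_{2\delta}(x_0))}\le C\|u\|_{L^2(B_\delta(x_0))}
\quad\text{for all small }\delta.
\]
In particular $u$ vanishes to finite order at every point. Its zero set has
Lebesgue measure zero.
\end{theorem}

\begin{theorem}\label{thm4}
Almost surely, for all $r,\epsilon\in(0,1)$ there are $C_r,C_\epsilon$ such
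that the following holds for all $x_0\in\T^3$ and $\lambda\ge1$. If $u$ is a
linear combination of eigenfunctions of $\cH$ with eigenvalues at most
$\lambda$, then
\begin{equation}\label{spec}
\|u\|_{L^2(\T^3)}\le e^{C_r\sqrt\lambda}\|u\|_{L^2(B_r(x_0))}.
\end{equation}
If $u$ is a single such eigenfunction, then
\begin{equation}\label{eig}
\|u\|_{L^2(B_{2\delta}(x_0))}\le
\exp(C_\epsilon\lambda^{1/2+\epsilon})\|u\|_{L^2(B_\delta(x_0))},
\qquad0<\delta\le1.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Almost surely, the $k$th eigenfunction of $\cH$ has at most $k$ nodal domains
for every $k$, and the parabolic Anderson model
$\partial_tu+\cH u=1_\omega f$ is null controllable in $L^2(\T^3)$ from every
nonempty open set $\omega$ in every positive time.
\end{corollary}

The power of $\lambda$ in \eqref{spec} is the same as for the Laplacian
\cite{LR,JL}. We do not know whether $\epsilon$ can be removed from
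\eqref{eig}, as it can for smooth coefficients \cite{DF}, or whether $s>1/4$
is necessary. Theorems~\ref{thm1} and \ref{thm2} are proved in
Sections~\ref{sec2} and \ref{sec3}, and the results on $\cH$ in
Section~\ref{sec4}.

\section{Three-sphere inequalities}\label{sec2}

This section contains the proof of Theorem~\ref{thm1}. Fix $\rho<1/16$ and
$\alpha\in(1/4,s)$. By \eqref{field},
${\mathbb E}|X(x)-X(x')|^2\le C|x-x'|^{2s}$, so Kolmogorov's theorem gives
$X\in C^\alpha$ almost surely. Put
\[
A=\{\rho^2/8<|z|<1/3\},\qquad A'=\{\rho^2/16<|z|<1/2\}.
\]
Let $\varphi\in C_0^\infty(\R^n)$ equal $\frac12(\log|z|)^2$ near
$\overline{A'}$, and let $\chi\in C_0^\infty(A')$ equal $1$ on $A$. Throughout,
$\beta\ge\beta_0$, where $\beta_0$ is a large integer depending on $n$ and
$\rho$. We write $\|\cdot\|$ for the norm of $L^2(\R^n)$ and set
\begin{gather*}
J=(\beta^2-\Delta)^{1/2},\qquad\|v\|_{(t)}=\|J^tv\|,\qquad
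Dv=(\beta v,\nabla v),\\
\nabla^\pm=\nabla\pm\beta\nabla\varphi,\qquad
P=-e^{\beta\varphi}\Delta e^{-\beta\varphi}.
\end{gather*}
Thus $\|v\|_{(1)}=\|Dv\|$ and
$\langle Pv,v'\rangle=\int\nabla^-v\cdot\nabla^+v'$. The adjoint $P^*$ is
obtained by changing the sign of $\varphi$. In the first three lemmas all
constants are deterministic and independent of $\beta$. We start from a
standard Carleman estimate.

\begin{lemma}\label{lem1}
For $v\in H^1_0(A')$ we have $\|v\|_{(1)}\le C\beta^{1/2}\|Pv\|_{(-1)}$.
\end{lemma}

\pf Near $\overline{A'}$ we have $\nabla\varphi\ne0$. If
$\zeta\perp\nabla\varphi$ and $|\zeta|=|\nabla\varphi|$ there, then
\[
\varphi''(\zeta,\zeta)+\varphi''(\nabla\varphi,\nabla\varphi)
=|z|^{-2}|\nabla\varphi|^2>0.
\]
H\"ormander's estimate \cite[Theorem~8.3.1]{Ho1} therefore gives
$\|f\|_{(2)}\le C\beta^{1/2}\|Pf\|$ for $f$ supported in a fixed neighborhood
of $\overline{A'}$. Take $f=\chi_1J^{-1}v$, where $\chi_1$ is a cut-off
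supported in that neighborhood and equal to $1$ on $A'$. In the
pseudodifferential calculus with parameter $\beta$, the commutators
$[P,\chi_1J^{-1}]$ and $[J^{-1},\chi_1]$ have orders $0$ and $-2$. Hence
\[
\|v\|_{(1)}\le\|f\|_{(2)}+C\|v\|\le C\beta^{1/2}(\|Pv\|_{(-1)}+\|v\|).
\]
The last term is absorbed because $\|v\|\le\beta^{-1}\|v\|_{(1)}$. \eproof

The next lemma says that approximate solutions cannot concentrate in $x$. It
improves Bernstein's inequality by a factor $\delta$. When $n=3$, integrals in
$y$ are omitted.

\begin{lemma}\label{lem2}
There is a linear map $S:H_0^1(A')\to H^1_0(B_1)$ with
$\|Sv\|_{(1)}\le C\|v\|_{(1)}$ and the following property. Suppose that
$\|v\|_{(1)}\le1$, $\delta\ge\beta^{-1/2}$, and either
$\|Pv\|_{(-1)}\le\delta$ or $\|P^*v\|_{(-1)}\le\delta$. Then
\begin{equation}\label{quasi}
\|v-Sv\|_{(1)}\le C\delta,\qquad
\sup_x\int|DSv(x,y)|^2dy\le C\beta^3\delta.
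\end{equation}
\end{lemma}

\pf We treat $P$; the same $S$ and the same proof work for $P^*$. Tile $\R^n$
by cubes $Q$ of side $\beta^{-1/2}$ and center $z_Q$. Choose
$\chi_Q\in C_0^\infty(2Q)$ with $\sum\chi_Q^2=1$ and
$|\nabla^j\chi_Q|\le C\beta^{j/2}$ for $j\le2$. Bounded overlap gives
\begin{equation}\label{overlap}
\Big\|\sum\chi_Qf_Q\Big\|_{(1)}^2\le C\sum\|f_Q\|_{(1)}^2,\qquad
\sum\|\chi_Qf\|_{(\pm1)}^2\le C\|f\|_{(\pm1)}^2,
\end{equation}
where the bound with index $-1$ is the dual of the first bound. Let
\[
P_Q=-\Delta+2\beta\nabla\varphi(z_Q)\cdot\nabla-\beta^2|\nabla\varphi(z_Q)|^2,
\qquad v_Q=\chi_Qv.
\]
Then $|P_Qv_Q-\chi_QPv|\le C\beta^{1/2}|Dv|1_{2Q}$. Since
$\|\cdot\|_{(-1)}\le\beta^{-1}\|\cdot\|$, we obtain
\begin{equation}\label{frozen}
\sum\|P_Qv_Q\|_{(-1)}^2\le C\delta^2,\qquad\sum\|v_Q\|_{(1)}^2\le C.
\end{equation}

The symbol $p_Q(\zeta)$ of $P_Q$ has real part
$|\zeta|^2-\beta^2|\nabla\varphi(z_Q)|^2$. Fix $C_0$ so that this is at least
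$\frac12(|\zeta|^2+\beta^2)$ for $|\zeta|\ge C_0\beta$ and all $Q$. Let $\Pi$
be the Fourier projection onto $|\zeta|\le C_0\beta$, and define
$Sv=\sum\chi_Q\Pi v_Q$. By \eqref{overlap}, $S$ is bounded. Moreover
$\|(1-\Pi)v_Q\|_{(1)}\le2\|P_Qv_Q\|_{(-1)}$, which with \eqref{overlap} and
\eqref{frozen} proves the first inequality in \eqref{quasi}.

For every real $E$, polar coordinates in $\R^3$ give
\[
\int_{\zeta'\in\R^3,\,|\zeta'|\le C_0\beta}
\frac{d\zeta'}{(|\zeta'|^2-E)^2+\delta^2\beta^4}
\le C\beta\int_\R\frac{dt}{t^2+\delta^2\beta^4}\le\frac C{\beta\delta}.
\]
Use Plancherel's theorem in $y$ and the Cauchy--Schwarz inequality in the
variable $\zeta'$ dual to $x$. For every $x$ this yields
\begin{align*}
\int|D\Pi v_Q(x,y)|^2dy
&\le\frac{C\beta}{\delta}\int_{|\zeta|\le C_0\beta}
(|p_Q|^2+\delta^2\beta^4)|\widehat{v_Q}|^2d\zeta\\
&\le C\beta^3\big(\delta^{-1}\|P_Qv_Q\|_{(-1)}^2+\delta\|v_Q\|_{(1)}^2\big).
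\end{align*}
As $|DSv|^2\le C\sum|D\Pi v_Q|^2$ pointwise, \eqref{frozen} gives the second
inequality. \eproof

Equip $\cV=H_0^1(A')$ and $H^1(\R^n)$ with the scalar product
$(\cdot,\cdot)$ of the norm $\|\cdot\|_{(1)}$. The bounded operator
$T=J^{-2}P:\cV\to H^1(\R^n)$ satisfies $(Tv,v')=\langle Pv,v'\rangle$ and
$\|Tv\|_{(1)}=\|Pv\|_{(-1)}$. Let $T=U|T|$ be its polar decomposition. By
Lemma~\ref{lem1}, $U$ is an isometry and
\begin{equation}\label{polar}
|T|\ge c\beta^{-1/2},\qquad\langle Pv,Uv'\rangle=(|T|v,v')
\quad(v,v'\in\cV).
\end{equation}
These operators are deterministic. We shall test the equation against
$\chi Uv$, and the following lemma controls the Gaussian terms that arise.

\begin{lemma}\label{lem3}
Let $x_0\in\R^3$, $0<r\le1$ and $\Lambda=\beta/r$. Let
\[
\Xi(x)=\sum_ka_kg_ke_k(x_0+rx),\qquad
b(v,v')=\int\Xi(x)\,Dv\cdot q(z)Dv'\,dz,
\]
where $(a_k)\in\ell^2$ and the matrix $q$ are deterministic,
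$|a_k|\le C_1\Lambda^{-3/2-s}$ and $|q|\le C_1$. Assume that $\Xi$ is almost
surely bounded. Outside an event of probability at most
$C\beta^{n+1}\exp(-c\Lambda^{2(s-\alpha)})$, every $v\in\cV$ satisfies
\begin{equation}\label{random}
|b(v,\chi Uv)|\le
C(\Lambda^{-\alpha}+\|\Xi\|_\infty)\,\beta^{1/4}\log\beta\;(|T|v,v).
\end{equation}
The constants do not depend on $x_0$ or $r$.
\end{lemma}

\pf Put $\delta_j=2^{-j}$. Let $\cV_0$ be the spectral subspace of $|T|$ for
$(\frac12,\infty)$, and for $j\ge1$ let $\cV_j$ be the one for
$(\delta_{j+1},\delta_j]$. By \eqref{polar}, only the $O(\log\beta)$ indices
with $\delta_j\ge c\beta^{-1/2}$ occur. We claim that, outside an event of the
stated probability, for all $i,j$ and all unit vectors $f\in\cV_i$,
$f'\in\cV_j$,
\begin{equation}\label{block}
|b(f,\chi Uf')|\le
C(\Lambda^{-\alpha}+\|\Xi\|_\infty)\max(\delta_i,\delta_j)^{1/2}.
\end{equation}
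This implies \eqref{random}. Indeed,
$\max(\delta_i,\delta_j)\le C\beta^{1/2}\delta_i\delta_j$, and for
$v=\sum v_j$ with $v_j\in\cV_j$ we have
\[
\Big(\sum\delta_j^{1/2}\|v_j\|_{(1)}\Big)^2\le C\log\beta\;(|T|v,v).
\]

If $i=0$ or $j=0$, then \eqref{block} is the Cauchy--Schwarz inequality. Let
$i,j\ge1$. For $f\in\cV_i$,
\[
\|f\|_{(1)}^2-C\beta^2\|f\|^2\le\langle Pf,f\rangle=(Tf,f)
\le\tfrac12\|f\|_{(1)}^2.
\]
So $\|\nabla f\|\le C\beta\|f\|$ on $\cV_i$. The min-max principle for the
Dirichlet Laplacian on a cube gives $\dim\cV_i\le C\beta^n$, and likewise for
$\cV_j$.

For unit vectors $f,f'$ we have $\|Pf\|_{(-1)}\le\delta_i$. Also, for every
$\phi\in H^1(\R^n)$, \eqref{polar} gives
\[
|\langle P\phi,\chi Uf'\rangle|
\le|\langle P(\chi\phi),Uf'\rangle|+C\beta^{-1}\|\phi\|_{(1)}
\le C\delta_j\|\phi\|_{(1)}.
\]
Thus $\|P^*(\chi Uf')\|_{(-1)}\le C\delta_j$, and Lemma~\ref{lem2} applies to
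$f$ and to a fixed multiple of $\chi Uf'$. By its first inequality,
\begin{equation}\label{replace}
|b(f,\chi Uf')-b(Sf,S\chi Uf')|\le C\|\Xi\|_\infty(\delta_i+\delta_j).
\end{equation}

Write $b(Sf,S\chi Uf')=\sum_kg_k(\Gamma_kf,f')$ with deterministic maps
$\Gamma_k:\cV_i\to\cV_j$. Explicitly,
$\Gamma_kf=a_k\int e_k(x_0+rx)\Theta_f(x)\,dx$, where $\Theta_f(x)\in\cV_j$ is
defined by
\[
(\Theta_f(x),f')=\int DSf\cdot q\,DS(\chi Uf')\,dy.
\]
The function $\Theta_f$ vanishes for $|x|\ge1$. The second inequality in
\eqref{quasi} gives
$\|\Theta_f(x)\|_{(1)}^2\le C\beta^3\delta_j\int|DSf(x,y)|^2dy$. By Parseval's
identity on $\T^3$,
\[
\sum_k\|\Gamma_kf\|_{(1)}^2
\le C\Lambda^{-3-2s}r^{-3}\int\|\Theta_f(x)\|_{(1)}^2dx
\le C\Lambda^{-2s}\delta_j.
\]
Exchanging the two factors gives
$\sum\|\Gamma_k^*f'\|_{(1)}^2\le C\Lambda^{-2s}\delta_i$. Hence
\[
\Sigma^2:=\max\Big(\Big\|\sum\Gamma_k^*\Gamma_k\Big\|_{\rm op},
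\Big\|\sum\Gamma_k\Gamma_k^*\Big\|_{\rm op}\Big)
\le C\Lambda^{-2s}\max(\delta_i,\delta_j).
\]
The tail bound for Gaussian series of $d_1\times d_2$ matrices
\cite[Theorem~1.5]{Tr} states that
\[
{\mathbb P}\Big(\Big\|\sum g_k\Gamma_k\Big\|_{\rm op}>t\Big)
\le(d_1+d_2)e^{-t^2/(2\Sigma^2)}.
\]
It passes from finite sums to our almost surely convergent series by Fatou's
lemma. Take $t=\Lambda^{-\alpha}\max(\delta_i,\delta_j)^{1/2}$ and sum the
probabilities over $i,j$. Together with \eqref{replace}, this proves
\eqref{block}. \eproof

Call $(z_0,r)$ a \emph{grid pair} if $r=1/\nu$ for a positive integer $\nu$,
and $x_0$ is congruent modulo $2\pi\Z^3$ to a point of
$\nu^{-2}\Z^3\cap[0,2\pi]^3$. The component $y_0$ is arbitrary. We write
$\tilde f(z)=f(z_0+rz)$. From now on constants may also depend on $K_0$ and on
the sample of $X$.

\begin{lemma}\label{lem4}
Almost surely, for every $K_0$ there are $r_1>0$ and $C$ with the following
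property. Let $\gamma$ satisfy \eqref{gamma}, let $(z_0,r)$ be a grid pair
with $r\le r_1$, and let $\beta\ge\beta_0$ be an integer. If $w\in H^1$ and
$F,f\in L^2$ have compact support in $A$ and
$\dv(\tilde\gamma\nabla w)=\dv F+f$, then
\begin{equation}\label{carl}
\beta\|e^{\beta\varphi}w\|+\|e^{\beta\varphi}\nabla w\|
\le C\big(\beta^{1/2}\|e^{\beta\varphi}F\|+\beta^{-1/2}\|e^{\beta\varphi}f\|\big).
\end{equation}
\end{lemma}

\pf Fix a radial $\psi\in C_0^\infty(\R^n)$ of integral one. A subscript
$\beta$ denotes convolution with $\beta^n\psi(\beta\,\cdot)$. With
$\Lambda=\beta/r$, every $g\in C^a$, $0<a<1$, satisfies
\begin{equation}\label{moll}
|\tilde g-\tilde g_\beta|+\beta^{-1}|\nabla\tilde g_\beta|
+\beta^{-2}|\Delta\tilde g_\beta|\le C\|g\|_{C^a}\Lambda^{-a}.
\end{equation}
Put $\Xi_1=\beta^{-2}\Delta\tilde X_\beta$, $\Xi_2=\tilde X-\tilde X_\beta$ and
\[
{\mathcal B}(v,v')=\int\big(\beta^2\Xi_1vv'+2\Xi_2\nabla^-v\cdot\nabla^+v'\big).
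\]
The coefficients of $\Xi_1$ and $\Xi_2$ are
$-\sigma_k|k/\Lambda|^2\widehat\psi(k/\Lambda,0)$ and
$\sigma_k(1-\widehat\psi(k/\Lambda,0))$. Since $\psi$ is even and $s\le1/2$,
both are bounded by
\[
C|\sigma_k|\min(1,|k/\Lambda|^2)\le C\Lambda^{-3/2-s},
\]
with deterministic $C$. So Lemma~\ref{lem3} applies to both terms of
${\mathcal B}$. The exceptional events involve neither $y_0$ nor $R$, and
\[
\sum_{\nu,\beta}\nu^6\beta^{n+1}\exp\big(-c(\beta\nu)^{2(s-\alpha)}\big)<\infty.
\]
By the Borel--Cantelli lemma, almost surely none of them occurs once $\nu$ is
large. Moreover $\|\Xi_1\|_\infty+\|\Xi_2\|_\infty\le C\Lambda^{-\alpha}$ by
\eqref{moll}. As $\alpha>1/4$, we conclude that
\begin{equation}\label{B}
|{\mathcal B}(v,\chi Uv)|\le Cr^\alpha(|T|v,v),\qquad v\in\cV,
\end{equation}
for all grid pairs with $r$ small and all integers $\beta\ge\beta_0$.

The rest of the proof is deterministic. Let
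$\ell=\tilde X_\beta+\tilde R_\beta$ and $d=\tilde X+\tilde R-\ell$, so that
$\tilde\gamma=e^{2\ell+2d}$. Set
\[
v=e^{\beta\varphi+\ell}w,\qquad v'=\chi Uv,\qquad
\phi=e^{\beta\varphi-\ell}v'.
\]
Using $v\nabla^+v'+v'\nabla^-v=\nabla(vv')$ and one integration by parts, we
find
\begin{align}
\int\tilde\gamma\nabla w\cdot\nabla\phi
&=\int e^{2d}(\nabla^-v-v\nabla\ell)\cdot(\nabla^+v'-v'\nabla\ell)\notag\\
&=\langle Pv,v'\rangle+{\mathcal B}(v,v')+{\mathcal E},\label{liou}
\end{align}
where
\begin{align*}
{\mathcal E}={}&\int(\Delta\tilde R_\beta+e^{2d}|\nabla\ell|^2)vv'
-\int(e^{2d}-1)\nabla\ell\cdot\nabla(vv')\\
&+\int(e^{2d}-1-2\Xi_2)\nabla^-v\cdot\nabla^+v'.
\end{align*}
By \eqref{moll},
\[
|d|+\beta^{-1}|\nabla\ell|\le C\Lambda^{-1/4},\qquad
|d-\Xi_2|+\beta^{-2}|\Delta\tilde R_\beta|\le C\Lambda^{-1/2}.
\]
Hence, by \eqref{polar},
$|{\mathcal E}|\le C\Lambda^{-1/2}\|v\|_{(1)}^2\le Cr^{1/2}(|T|v,v)$. Since
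$\chi=1$ on $A$, we also have $\langle Pv,v'\rangle=(|T|v,v)$. For small $r$,
\eqref{B} and \eqref{liou} now give
\[
\tfrac c2\beta^{-1/2}\|v\|_{(1)}^2\le\tfrac12(|T|v,v)
\le\int(F\cdot\nabla\phi-f\phi).
\]
The functions $\ell$ and $\beta^{-1}\nabla\ell$ are uniformly bounded. So the
last integral is at most
$C(\|e^{\beta\varphi}F\|+\beta^{-1}\|e^{\beta\varphi}f\|)\|v\|_{(1)}$, and the
left side of \eqref{carl} is at most $C\|v\|_{(1)}$. \eproof

\noindent{\it Proof of Theorem~\ref{thm1}.}
First let $(z_0,r)$ be a grid pair with $r$ small, and assume \eqref{ineq}
only in $B_{r/2}(z_0)$. Rename $\tilde w$ and $r\tilde F$ as $w$ and $F$. Then
in $B_{1/2}$
\[
\dv(\tilde\gamma\nabla w)=\dv F+g,\qquad|g|\le K_0r(|w|+|\nabla w|).
\]
Choose $\eta\in C_0^\infty(A)$ with $\eta=1$ for $\rho^2/4\le|z|\le1/4$. We
have
\begin{equation}\label{cut}
\dv(\tilde\gamma\nabla(\eta w))
=\dv(\eta F+\tilde\gamma w\nabla\eta)+\eta g
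+(\tilde\gamma\nabla w-F)\cdot\nabla\eta.
\end{equation}
Apply \eqref{carl} to $\eta w$. Since
$|\eta g|\le K_0r(|\eta w|+|\nabla(\eta w)|+|w\nabla\eta|)$, the terms with
$\eta w$ and $\nabla(\eta w)$ are absorbed for small $r$. On the support of
$\nabla\eta$ we bound $\nabla w$ by Caccioppoli's inequality. With
\[
I_1=\|w\|_{L^2(B_{\rho^2/2})}+\|F\|_{L^2(B_{1/2})},\qquad
I_2=\|w\|_{L^2(B_{1/2})}+\|F\|_{L^2(B_{1/2})},
\]
and with $\varphi$ regarded as a decreasing function of $|z|$ on $A'$, we get
\[
\|e^{\beta\varphi}\eta w\|
\le C\big(e^{\beta\varphi(\rho^2/8)}I_1+e^{\beta\varphi(1/4)}I_2\big).
\]
Restrict the left side to $|z|<2\rho$ and use
$\|w\|_{L^2(B_{\rho^2/4})}\le I_1$. This gives
\begin{equation}\label{opt}
\|w\|_{L^2(B_{2\rho})}\le C(e^{a\beta}I_1+e^{-b\beta}I_2),
\end{equation}
where $a=\varphi(\rho^2/8)-\varphi(2\rho)$ and
$b=\varphi(2\rho)-\varphi(1/4)$. As $\rho\to0$ we have $a/b\to3$. We fix
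$\rho_0$ so that $a\le4b$ for $\rho\le\rho_0$.

After enlarging $C$, \eqref{opt} holds for every real $\beta\ge0$, as one sees
by using the integer $\beta_0+\lceil\beta\rceil$. Choose
$e^{5b\beta}=I_2/I_1$, or let $\beta\to\infty$ if $I_1=0$. We obtain
\begin{equation}\label{gridthree}
\|w\|_{L^2(B_{2\rho})}\le CI_1^{1/5}I_2^{4/5}.
\end{equation}

For arbitrary $z_0$ and small $r$, take a grid pair $(z_0',r')$ with
$r'=1/\lceil1/r\rceil$ and $|z_0'-z_0|\le2r^2$. If $r_0$ is small enough, then
\[
B_{\rho r}(z_0)\subset B_{2\rho r'}(z_0'),\quad
B_{\rho^2r'/2}(z_0')\subset B_{\rho^2r}(z_0),\quad
B_{r'/2}(z_0')\subset B_r(z_0).
\]
Scaling \eqref{gridthree} back gives \eqref{three}. \eproof

\section{Doubling inequalities and vanishing order}\label{sec3}

We turn to Theorem~\ref{thm2}, following the scheme of
\cite[Section~3]{LNW}. The second Carleman estimate is the classical one with
half-integer powers, written for a right side in divergence form.

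\begin{lemma}\label{lem5}
Let $m\in\{\frac32,\frac52,\dots\}$ and $\mu=m+n/2$. If $u\in H^1$ and
$F,f\in L^2$ have compact support in $\R^n\setminus\{0\}$ and
$\Delta u=\dv F+f$, then
\begin{equation}\label{power}
m\||z|^{-\mu}u\|+\||z|^{1-\mu}\nabla u\|
\le C_n\big(m\||z|^{1-\mu}F\|+\||z|^{2-\mu}f\|\big).
\end{equation}
\end{lemma}

\pf Put $\tau=\log|z|$ and $u=e^{m\tau}v$. Then
$\Delta u=e^{(m-2)\tau}{\mathcal L}v$, where
\[
{\mathcal L}=(\partial_\tau+m)^2+(n-2)(\partial_\tau+m)+\Delta_{S^{n-1}}.
\]
Let ${\mathcal J}=(m^2-\partial_\tau^2-\Delta_{S^{n-1}})^{1/2}$. On
$e^{i\sigma\tau}$ times a spherical harmonic of degree $j$, the operator
${\mathcal L}$ acts as $(i\sigma+m-j)(i\sigma+m+j+n-2)$, and ${\mathcal J}$
acts as $p=(m^2+\sigma^2+j(j+n-2))^{1/2}$. The second factor has modulus at
least $p$. The first has modulus $d\ge1/2$, and $p\le2m+n+2d\le Cmd$. Thus, in
$L^2(\R\times S^{n-1})$,
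\[
\|{\mathcal J}v\|\le Cm\|{\mathcal J}^{-1}{\mathcal L}v\|.
\]
The left side of \eqref{power} is at most $C\|{\mathcal J}v\|$. For a test
function $\phi$ on the cylinder,
\[
|\langle{\mathcal L}v,\phi\rangle|=|\langle\Delta u,|z|^{2-n-m}\phi\rangle|
\le C\big(\||z|^{1-\mu}F\|+m^{-1}\||z|^{2-\mu}f\|\big)\|{\mathcal J}\phi\|,
\]
and \eqref{power} follows by duality. \eproof

\noindent{\it Proof of Theorem~\ref{thm2}.}
Work on the event where Theorem~\ref{thm1} holds for all rational
$\rho\le\rho_0$, and fix such a $\rho$ with
\begin{equation}\label{rho}
4\rho^{1/4}\le4^{-1/\epsilon}.
\end{equation}
Apply \eqref{three} with $F=0$ along a chain of small balls. It shows that a
solution on a connected open set which vanishes near one point vanishes
identically. Hence $M>0$ on $(0,r]$. We take $z_0$ as the origin and put
\[
N_j=\log\frac{M(\rho^jr)}{M(\rho^{j+1}r)}.
\]
The fifth power of \eqref{three} gives $N_{j+1}\le4N_j+C$. So, for any
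sufficiently large constant $C_3$,
\begin{equation}\label{growth}
N_j+C_3\le4^jL\quad(j\ge0),\qquad L:=N_0+C_3.
\end{equation}

Let $t\le r$ and $\delta\le\rho t$. Choose $\eta$ supported in
$\delta/3\le|z|\le2t/3$, equal to $1$ for $\delta/2\le|z|\le t/2$, with
$|\nabla\eta|\le C/|z|$. Put $u=\eta w$ and $\gamma_0=\gamma/\gamma(0)$. As in
\eqref{cut},
\[
\Delta u=\dv\big((1-\gamma_0)\nabla u+\gamma_0w\nabla\eta\big)
+\eta g+\gamma_0\nabla w\cdot\nabla\eta,
\]
where $|g|\le C(|w|+|\nabla w|)$. In $B_t$ we have $|1-\gamma_0|\le Ct^{1/4}$.
Hence there is $c_1\in(0,1)$ such that the terms with $u$ and $\nabla u$ on
the right of \eqref{power} are absorbed whenever
\begin{equation}\label{cond1}
mt^{1/4}\le c_1.
\end{equation}
Caccioppoli's inequality bounds the remaining terms, and division by $m$ gives
\[
\||z|^{-\mu}u\|\le C\big((\delta/3)^{-\mu}M(\delta)+(t/2)^{-\mu}M(t)\big).
\]
For $\delta\le t'\le t/2$ we have
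$M(t')\le M(\delta)+(t')^\mu\||z|^{-\mu}u\|$. Therefore
\begin{equation}\label{two}
(t')^{-\mu}M(t')\le C_2\big((\delta/3)^{-\mu}M(\delta)+(t/2)^{-\mu}M(t)\big),
\end{equation}
with $C_2\ge1$ independent of $m,\delta,t,t'$. Suppose also that
\begin{equation}\label{cond2}
2C_2(t/2)^{-\mu}M(t)\le(\rho t)^{-\mu}M(\rho t).
\end{equation}
Then \eqref{two} with $t'=\rho t$ gives
$(t/2)^{-\mu}M(t)\le(\delta/3)^{-\mu}M(\delta)$. Inserting this in \eqref{two}
with $t'=2\delta$, we obtain
\begin{equation}\label{small}
M(2\delta)\le2C_26^\mu M(\delta),\qquad0<\delta\le\rho t.
\end{equation}

It remains to meet \eqref{cond1} and \eqref{cond2} together. Fix
$C_3\ge2+\log(2C_2)$ in \eqref{growth}. Let $j$ be the least integer with
$4^j\ge(2L/c_1)^\epsilon$, let $t=\rho^jr$, and choose a half-integer
$m\in[4^jL,2\cdot4^jL]$. By \eqref{rho},
\[
mt^{1/4}\le2L(4\rho^{1/4})^j\le2L\,4^{-j/\epsilon}\le c_1,
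\]
which is \eqref{cond1}. By \eqref{growth},
$(2\rho)^{-\mu}\ge e^m\ge2C_2e^{N_j}$, which is \eqref{cond2}. Since
$4^jL\le CL^{1+\epsilon}$, \eqref{small} proves \eqref{doub} for
$\delta\le\rho t$.

If $\rho t<\delta\le r/2$, choose $i\ge0$ with
$\rho^{i+1}r<2\delta\le\rho^ir$. Then $i\le j$ and $\delta>\rho^{i+2}r$, so
the left side of \eqref{doub} is at most
$N_i+N_{i+1}\le5\cdot4^jL\le CL^{1+\epsilon}$. \eproof

\section{The Anderson Hamiltonian and spectral inequalities}\label{sec4}

Put $X=(\Delta-1)^{-1}\xi$, which has the form \eqref{field} with $s=1/2$. We
use the known description of $\cH$ by an exponential transform; see
\cite[Section~2.2]{GUZ} and \cite{MZ,MO}. There are smooth random functions
$W_\kappa$ such that, in probability and for every $a\in(0,1/2)$,
\begin{gather*}
W_\kappa\to W\quad\text{in }C^a,\\
e^{2W_\kappa}(\xi_\kappa+c_\kappa-\Delta W_\kappa-|\nabla W_\kappa|^2)\to Y
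\quad\text{in }C^{a-1}.
\end{gather*}
Almost surely $W-X\in C^{2a}$, and $\cH$ is the self-adjoint operator on
$L^2(\T^3)$ associated with the closed semibounded form
\begin{equation}\label{form}
{\mathfrak h}(e^Wv,e^Wv')=\int e^{2W}\nabla v\cdot\nabla v'+\langle Y,vv'\rangle,
\qquad v,v'\in H^1(\T^3).
\end{equation}
Here we write $Y=b_0-\dv G$, with $b_0$ constant and $G\in C^a$, and
$\langle Y,vv'\rangle=\int(b_0vv'+G\cdot\nabla(vv'))$. The resolvent is
compact. We denote the eigenvalues by $\lambda_1\le\lambda_2\le\cdots$ and
orthonormal eigenfunctions by $u_j$.

A solution of \eqref{and} is a function $u\in e^WH^1_{loc}(\Omega)$ for which
there is $f$ with $|f|\le K|u|$ and ${\mathfrak h}(u,\phi)=\int f\phi$ for all
$\phi\in e^WH^1$ of compact support in $\Omega$. The next lemma is the usual
ground state transform.

\begin{lemma}\label{lem6}
Almost surely $\cH$ has a ground state $h=e^{X+R}$ with $R\in C^{1/2}(\T^3)$.
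Moreover $e^WH^1=hH^1$, and
\begin{equation}\label{gs}
{\mathfrak h}(hw,hw')=\int h^2(\nabla w\cdot\nabla w'+\lambda_1ww'),
\qquad w,w'\in H^1(\T^3).
\end{equation}
\end{lemma}

\pf The Rayleigh quotient of \eqref{form} is unchanged when $v$ is replaced by
$|v|$. So there is a ground state $h=e^Wv_1$ with $v_1\ge0$, and
\[
-\dv(e^{2W}\nabla v_1+Gv_1)+G\cdot\nabla v_1+(b_0-\lambda_1e^{2W})v_1=0.
\]
All coefficients are H\"older continuous. The $C^{1,a}$ regularity of weak
solutions and Harnack's inequality \cite[Sections~8.8 and 8.11]{GT} give
$v_1\in C^1$ and $v_1>0$. Hence $R=W-X+\log v_1\in C^{1/2}$ and
$e^WH^1=hH^1$. For smooth $w$,
\[
{\mathfrak h}(hw,hw)-\lambda_1\int h^2w^2
={\mathfrak h}(hw,hw)-{\mathfrak h}(h,hw^2)=\int h^2|\nabla w|^2.
\]
Polarization and density give \eqref{gs}. \eproof

From now on $\gamma=h^2$, extended periodically. It satisfies \eqref{gamma}
for $n=3$ and for $n=4$, and $h$ is bounded above and away from zero.

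\medskip
\noindent{\it Proof of Theorem~\ref{thm3}.}
By \eqref{gs}, $w=u/h$ satisfies $|\dv(\gamma\nabla w)|\le C|w|$ in $\Omega$.
As noted in Section~\ref{sec3}, it cannot vanish on a ball.
Theorem~\ref{thm2} with $n=3$ gives the doubling inequality. Iterating it
bounds $\|u\|_{L^2(B_\delta(x_0))}$ from below by a power of $\delta$.

For the last assertion we argue as in \cite{FG}. Let $Z$ be the zero set of
$w$. The inequalities of H\"older, Sobolev and Caccioppoli give
\[
M(\delta)\le|B_\delta\setminus Z|^{1/3}\|w\|_{L^6(B_\delta)}
\le C\delta^{-1}|B_\delta\setminus Z|^{1/3}M(2\delta).
\]
At a density point of $Z$ this contradicts doubling as $\delta\to0$. So
$|Z|=0$. \eproof

\noindent{\it Proof of Theorem~\ref{thm4}.}
We add a variable as in \cite{LR,JL}, and treat Cauchy data as a source term
as in \cite{ARRV}. Fix $\rho$ and $r_0$ from Theorem~\ref{thm1} with $n=4$. It
suffices to prove \eqref{spec} for $r\le r_0$ and $u=\sum a_ju_j\ne0$. Let
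$\omega_j=(\lambda_j-\lambda_1)^{1/2}\le C\sqrt\lambda$ and
\[
\Phi(x,y)=\sum_ja_j\frac{\sinh(\omega_jy)}{\omega_j}\frac{u_j(x)}{h(x)},
\]
where the first quotient means $y$ if $\omega_j=0$. By \eqref{gs},
$\dv(\gamma\nabla\Phi)=0$ in $\R^4$. The function $\Phi$ is odd in $y$, so
$\Phi^+=1_{\{y>0\}}\Phi$ lies in $H^1_{loc}$. It satisfies
\[
\dv(\gamma\nabla\Phi^+-F)=0,\qquad F=(0,0,0,1_{\{y>0\}}hu).
\]
Let $E=e^{C\sqrt\lambda}\|u\|_{L^2(\T^3)}$, with $C$ so large that $E$ bounds
the $L^2$ norms of $\Phi$ and $F$ on $\T^3\times(-2,2)$. Put
\[
\vartheta=\|u\|_{L^2(B_r(x_0))}/E,\qquad
p(x)=\|\Phi\|_{L^2(B_{\rho^2r}(x,0))}/E.
\]

Apply \eqref{three} to $\Phi^+$ with center $(x_0,-\rho^2r)$. The function
vanishes on the smallest ball, and the middle ball contains
$B_{\rho^2r}(x_0,0)$. Thus $p(x_0)\le C\vartheta^{1/5}$. Applying
\eqref{three} to $\Phi$ with center $(x,0)$ gives $p(x')\le Cp(x)^{1/5}$
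whenever $|x-x'|\le\rho^2r$. Every point of $\T^3$ is reached from $x_0$ in a
fixed number of such steps. Hence $\sup p\le C\vartheta^\theta$, with $C$ and
$\theta>0$ independent of $x_0$, $\lambda$ and $u$.

Let $l=\rho^2r/2$, and cover $\T^3\times(0,l)$ by finitely many balls
$B_{\rho^2r}(x,0)$. By orthogonality and $\sinh t\ge t$,
\[
\frac{l^3}3\|u\|_{L^2(\T^3)}^2\le\int_0^l\!\!\int_{\T^3}h^2\Phi^2
\le C\vartheta^{2\theta}E^2.
\]
So $\vartheta\ge e^{-C_r\sqrt\lambda}$, which implies \eqref{spec}.

Now let $u$ be an eigenfunction with eigenvalue $\lambda_j\le\lambda$. We
apply Theorem~\ref{thm2}, with its own $\rho$ and $r_0$, to the solution
$w=e^{\omega_jy}u/h$ on $B_{r_0}(x_0,0)\subset\R^4$. For $t\le r_0$,
\[
ct^{1/2}\|u\|_{L^2(B_{t/2}(x_0))}\le M(t)
\le e^{C\sqrt\lambda}t^{1/2}\|u\|_{L^2(B_t(x_0))}.
\]
With \eqref{spec}, this gives $\log(M(r_0)/M(\rho r_0))\le C\sqrt\lambda$. Two
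applications of \eqref{doub} then give
$M(4\delta)\le\exp(C\lambda^{1/2+\epsilon})M(\delta)$ for $\delta\le r_0/4$,
and \eqref{eig} follows for these $\delta$. For larger $\delta$ it follows
from \eqref{spec}. \eproof

\noindent{\it Proof of Corollary~\ref{cor}.}
The function $w=u_k/h$ is continuous by elliptic regularity. Suppose that it
has distinct nodal domains $D_1,\dots,D_{k+1}$. Each $w1_{D_i}$ lies in $H^1$.
Some nonzero combination of $u_k1_{D_1},\dots,u_k1_{D_k}$ is orthogonal to
$u_1,\dots,u_{k-1}$. By \eqref{gs} its Rayleigh quotient is $\lambda_k$, so it
is an eigenfunction. It vanishes on $D_{k+1}$, contrary to
Theorem~\ref{thm3}.

For the second assertion we use the Lebeau--Robbiano theorem in its abstract
form \cite{LR,LM}. It states that if a semibounded self-adjoint operator $\cH$
satisfies \eqref{spec} on a ball contained in $\omega$, then for every
$t_0>0$ and every initial value in $L^2$ there is
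$f\in L^2((0,t_0)\times\omega)$ for which the solution of
$\partial_tu+\cH u=1_\omega f$ vanishes at time $t_0$. Theorem~\ref{thm4}
supplies the hypothesis. \eproof

\begin{thebibliography}{99}
\small
\bibitem{ARRV} G. Alessandrini, L. Rondi, E. Rosset and S. Vessella, The stability for the Cauchy problem for elliptic equations, Inverse Problems 25 (2009), 123004.
\bibitem{AC} R. Allez and K. Chouk, The continuous Anderson hamiltonian in dimension two, arXiv:1511.02718.
\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, preprint, 2025.
\bibitem{Bo} J. Bourgain, On random Schr\"odinger operators on $\Z^2$, Discrete Contin. Dyn. Syst. 8 (2002), 1--15.
\bibitem{FG} D. G. de Figueiredo and J.-P. Gossez, Strict monotonicity of eigenvalues and unique continuation, Comm. PDE 17 (1992), 339--346.
\bibitem{DF} H. Donnelly and C. Fefferman, Nodal sets of eigenfunctions on Riemannian manifolds, Invent. Math. 93 (1988), 161--183.
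\bibitem{GL} N. Garofalo and F.-H. Lin, Monotonicity properties of variational integrals, $A_p$ weights and unique continuation, Indiana Univ. Math. J. 35 (1986), 245--268.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.
\bibitem{GUZ} M. Gubinelli, B. Ugurcan and I. Zachhuber, Semilinear evolution equations for the Anderson Hamiltonian in two and three dimensions, Stoch. PDE Anal. Comput. 8 (2020), 82--149.
\bibitem{Ho1} L. H\"ormander, Linear Partial Differential Operators, Springer, 1963.
\bibitem{Ho2} L. H\"ormander, Uniqueness theorems for second order elliptic differential equations, Comm. PDE 8 (1983), 21--64.
\bibitem{JK} D. Jerison and C. E. Kenig, Unique continuation and absence of positive eigenvalues for Schr\"odinger operators, Ann. of Math. 121 (1985), 463--494.
\bibitem{JL} D. Jerison and G. Lebeau, Nodal sets of sums of eigenfunctions, in Harmonic Analysis and Partial Differential Equations, Univ. Chicago Press, 1999, 223--239.
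\bibitem{Jez} C. Jeznach, arXiv preprint on unique continuation for Osgood and for isotropic H\"older coefficients, 2025.
\bibitem{Lab} C. Labb\'e, The continuous Anderson hamiltonian in $d\le3$, J. Funct. Anal. 277 (2019), 3187--3235.
\bibitem{LR} G. Lebeau and L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, Comm. PDE 20 (1995), 335--356.
\bibitem{LNW} C.-L. Lin, S. Nagayasu and J.-N. Wang, Quantitative uniqueness for the power of the Laplacian with singular coefficients, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 10 (2011), 513--529.
\bibitem{LNaW} C.-L. Lin, G. Nakamura and J.-N. Wang, Quantitative uniqueness for second order elliptic operators with strongly singular coefficients, Rev. Mat. Iberoam. 27 (2011), 475--491.
\bibitem{MZ} T. Matsuda and W. van Zuijlen, Anderson Hamiltonians with singular potentials, arXiv preprint, 2022.
\bibitem{KM} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, Arch. Rational Mech. Anal. 54 (1974), 105--117.
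\bibitem{LM} L. Miller, A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups, Discrete Contin. Dyn. Syst. Ser. B 14 (2010), 1465--1485.
\bibitem{Mo} N. Moench, arXiv preprint on unique continuation for the continuous Anderson operator in dimensions one and two, 2025.
\bibitem{MO} A. Mouzard and E. M. Ouhabaz, A simple construction of the Anderson operator via its quadratic form in dimensions two and three, arXiv preprint, 2023.
\bibitem{PPU} L. P\"aiv\"arinta, A. Panchenko and G. Uhlmann, Complex geometrical optics solutions for Lipschitz conductivities, Rev. Mat. Iberoam. 19 (2003), 57--72.
\bibitem{Pl} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, Bull. Acad. Polon. Sci. 11 (1963), 95--100.
\bibitem{SSW} W. Schlag, C. Shubin and T. Wolff, Frequency concentration and location lengths for the Anderson model at small disorders, J. Anal. Math. 88 (2002), 173--220.
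\bibitem{Tr} J. A. Tropp, User-friendly tail bounds for sums of random matrices, Found. Comput. Math. 12 (2012), 389--434.
\end{thebibliography}

\end{document}
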